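\documentclass[11pt, notitlepage]{article}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\half}{\tfrac{1}{2}}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\KR}{KR}
\DeclareMathOperator{\KO}{KO}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\LL}{L}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\MSO}{MSO}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\sign}{sign}
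\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\Arf}{Arf}

\begin{document}

\title{Real $K$-theory, the cyclotomic trace and the simple surgery obstructions of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the assembly map in the simple $L$-theory of the integral group-ring of a finite group $\pi$. This map computes the obstructions to surgery on closed oriented manifolds up to simple homotopy equivalence. We prove that all of its higher signature components vanish. We also prove that its values depend only on the stable $11$-type of $B\pi$, so that its Arf components vanish outside a set of codimensions of density zero which is independent of $\pi$.

Both results use the filtration of $L$-theory induced by the Postnikov tower of algebraic $K$-theory. The second one follows from a uniform nilpotence theorem for this filtration, which we deduce from the cyclotomic trace and from the Quillen--Lichtenbaum theorem.
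\end{abstract}

\tableofcontents

\section*{Introduction}

In \cite{DO} Dotto and Ogle regard $L$-theory as the geometric fixed points of a real algebraic $K$-theory spectrum $\KR$, and they propose to study the $L$-theoretic assembly map by trace methods. Their aim is the Novikov conjecture, which predicts that the kernel of this map is torsion. The geometric problem behind the conjecture is integral: the kernel records which normal invariants of a closed manifold are realized by homotopy equivalences. In this paper we apply real $K$-theory and the cyclotomic trace to this integral problem for finite groups, where it is known as the oozing problem.

Let $\pi$ be a finite group, and let
\[
\A\colon \LL(\Z)\wedge B\pi_+\longrightarrow \LL^s(\Z[\pi])
\]
be the assembly map into Wall's simple quadratic $L$-theory. The groups $\LL^s_\ast(\Z[\pi])$ are finitely generated and have no odd torsion \cite{Wall}. Localized at $2$, the spectrum $\LL(\Z)$ is a wedge of Eilenberg--MacLane spectra, and the splitting of Taylor and Williams \cite{TW} decomposes $\A$ into signature and Arf components
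\[
\mathcal{I}_j\colon H_j(\pi;\Z_{(2)})\longrightarrow \LL^s_j(\Z[\pi])_{(2)}
\qquad\mbox{and}\qquad
\kappa_j\colon H_j(\pi;\F_2)\longrightarrow \LL^s_{j+2}(\Z[\pi]).
\]
The problem is to decide in which codimensions $j$ these maps can be non-zero. Cappell and Shaneson \cite{CS} showed that $\kappa_3\neq 0$ for the quaternion group. Hambleton, Milgram, Taylor and Williams \cite{HMTW} treated the $L$-groups in which Whitehead torsions in the subgroup $Cl_1(\Z[\pi])$ of the Whitehead group are ignored. In those groups $\mathcal{I}_j$ vanishes for $j>0$, and $\kappa_j$ vanishes unless $j\leq 3$ or $j$ is a power of $2$. Non-trivial obstructions in codimension $4$ have since been found by Hambleton and \"Unl\"u \cite{HU}.

The vanishing results of \cite{HMTW} apply to surgery up to homotopy equivalence. They do not apply to surgery up to simple homotopy equivalence, which is the version required by the $s$-cobordism theorem. The difficulty is that $Cl_1(\Z[\pi])$ is the cokernel of a map out of $\K_2(\Z_2[\pi])$, see \cite{Oliver}, and that it is not detected on the subquotients of $\pi$ which detect its rational representations. We know of no earlier vanishing theorem in $\LL^s$ which holds for all finite groups.

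Our first result settles the problem for the signature components. We let $E_8\in \LL_0(\Z)$ denote the class of the Milnor surgery problem. The following is proved in \S\ref{secsign}.

\begin{thm}\label{thmsign}
Let $\pi$ be a finite group. Then $\mathcal{I}_j=0$ for every $j>0$. Equivalently, for every closed oriented smooth manifold $M$ with a map to $B\pi$, the simple surgery obstruction of $M\times E_8$ is $\sign(M)\cdot E_8$.
\end{thm}

The Arf components do not all vanish, but they see only a bounded part of $B\pi$. We write $\alpha(j)$ for the number of ones in the binary expansion of $j$. The following is in \S\ref{secapp}.

\begin{thm}\label{thmarf}
Let $\pi$ be a finite group. For every $12$-connective spectrum $T$ and every map $T\to\Sigma^\infty B\pi$, the composite
\[
\LL(\Z)\wedge T\longrightarrow \LL(\Z)\wedge B\pi_+\stackrel{\A}{\longrightarrow} \LL^s(\Z[\pi])
\]
is zero on homotopy groups. Thus $\A(x)$ depends only on the image of $x$ in the $\LL(\Z)$-homology of $\mathbb{S}\vee\tau_{\leq 11}\Sigma^\infty B\pi$. Moreover $\kappa_j=0$ whenever $\alpha(j)\geq 12$.
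\end{thm}

A degree one normal map $f\colon N\to M$ has a Kervaire class $k(f)\in H^{4\ast+2}(M;\F_2)$. We let $\Arf_j(f)\in H_j(\pi_1M;\F_2)$ be the image of the $j$-dimensional component of $(V^2\cup k(f))\cap [M]$, where $V$ is the total Wu class of $M$.

\begin{cor}\label{cormain}
Let $f\colon N\to M$ be a degree one normal map of closed oriented topological $n$-manifolds, where $M$ is connected and $\pi_1M$ is finite. The simple surgery obstruction of $f$ is
\[
\tfrac{1}{8}(\sign N-\sign M)\cdot E_8\ +\sum_{\substack{j\equiv n-2\ (4)\\ \alpha(j)\leq 11}}\kappa_j(\Arf_j(f)).
\]
In particular if $n\geq 5$, the signatures agree and $k(f)=0$, then $f$ is normally cobordant to a simple homotopy equivalence.
\end{cor}

Theorem \ref{thmarf} falls short of a complete solution for the Arf components. We do not decide which of the remaining $\kappa_j$ are non-zero, and we do not expect the constant $12$ to be optimal. Since our groups are finite, the results have no bearing on the rational Novikov conjecture.

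The proofs use the Weiss--Williams map $\Xi\colon \LL\to\K^{t\Z/2}$ of \cite{WW}, which is the canonical map from the geometric fixed points of $\KR$ to its Tate construction. It defines a filtration
\[
F^m\LL:=\fib\big(\LL\longrightarrow(\tau_{<m}\K)^{t\Z/2}\big),
\]
and $F^2\LL$ maps to simple $L$-theory. For Theorem \ref{thmsign} we lift $E_8$ to filtration two in the relative theory of $\Z\to\Z_2$. Multiplication by this lift turns projective null-cobordisms over $\Z[\half][\pi]$ into simple null-cobordisms over $\Z[\pi]$. The Kervaire form has no such lift. It is however a transfer from the ring
\[
\OO=\Z[\rho],\qquad \rho=\tfrac{1+\sqrt5}{2},
\]
with the Galois involution, and over this ring the filtration is uniformly nilpotent. The following is proved in \S\ref{secnil}.

\begin{thm}\label{thmnil}
Let $\pi$ be a finite $2$-group. The map $\Xi\colon \LL(\OO[\pi])\to \K(\OO[\pi])^{t\Z/2}$ is an equivalence, and for every $m\geq 2$ the map
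\[
F^{m+10}\LL(\OO[\pi])\longrightarrow F^m\LL(\OO[\pi])
\]
is null-homotopic.
\end{thm}

The cyclotomic trace enters here, and its role is the opposite of the one it has in \cite{DO}. We do not use it to detect classes. We use it to show that the $2$-adic group-ring contributes nothing to the Tate construction beyond its residue field, without computing its $K$-groups.

Three of the ideas that we use come from \cite{HMTW}: the passage to relative $L$-groups, the reduction to subquotients of normal rank one, and the ring $\OO$, whose use builds on work of Clauwens \cite{Clauwens}. Measuring a Tate spectral sequence by the nilpotence of the Euler class is in the spirit of \cite{MNN}.

The paper is organized as follows. In \S\ref{secfil} we set up the filtration and relate it to the simple assembly map. In \S\ref{secsign} we treat the signature components. In \S\ref{secnil} we prove the nilpotence theorem, and in \S\ref{secapp} we apply it to the Arf components.

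\subsection*{Notation and conventions}

Except for $\KR$, a $\Z/2$-spectrum will mean a spectrum with a $\Z/2$-action, that is a functor from $B\Z/2$ to spectra. We write $X^t$ for its Tate construction and $X^\wedge$ for its $2$-completion. If $X$ is bounded below, then $X^t$ is $2$-complete and $X^t\simeq (X^\wedge)^t$ \cite[I.2.9]{NS}. A spectrum is $m$-connective if its homotopy vanishes below degree $m$, and $m$-truncated if it vanishes above degree $m$. The space of equivariant maps from an $m$-connective to an $(m-1)$-truncated $\Z/2$-spectrum is contractible.

We let $\sigma$ be the sign representation, and $a^n\colon S^{-n\sigma}\wedge X\to X$ the map induced by $S^0\subset S^{n\sigma}$. It induces an equivalence on Tate constructions, and $a$ is null if $X$ is induced. If $a^n$ and $a^k$ are null on the outer terms of a fiber sequence, then $a^{n+k}$ is null on the middle term.

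The ring of $2$-adic integers is $\Z_2$. The involution of a group-ring $R[\pi]$ combines the involution of $R$ with the inversion of $\pi$.

\section{The Weiss--Williams filtration of $L$-theory}\label{secfil}

\subsection{The filtration}

We use the real $K$-theory of Poincar\'e categories from \cite{C1,C2}. For a Poincar\'e category $\C$, the genuine $\Z/2$-spectrum $\KR(\C)$ has underlying spectrum the connective $K$-theory $\K(\C)$, fixed points $\GW(\C)$ and geometric fixed points $\LL(\C)$. This gives a natural map $\Xi\colon \LL(\C)\to\K(\C)^t$. We denote its fiber by $\Delta(\C)$. It is also the fiber of $\GW(\C)\to \K(\C)^{h\Z/2}$.

A ring with involution $R$ stands for its category of perfect complexes with the quadratic Poincar\'e structure, so that $\LL(R)$ is projective quadratic $L$-theory. Shifting the Poincar\'e structure twists $\K$ by $S^{n-n\sigma}$. This commutes with Postnikov truncations, and it only suspends $\LL$ and the Tate constructions. We will need the following standard facts, see \cite{C2}, and \cite{Ran80,WW} for the Rothenberg sequence in ii).
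\begin{enumerate}[i)]
\item The functors $\K$ and $\LL$, and hence $\Delta$, send Poincar\'e--Verdier sequences to fiber sequences.
\item The inclusion of a dense Poincar\'e subcategory is injective on $\K_0$, and it induces equivalences on $\tau_{\geq1}\K$ and on $\Delta$.
\item Metabolic and hyperbolic categories have trivial $L$-theory, and their $K$-theory is naturally an induced $\Z/2$-spectrum.
\end{enumerate}
For a Poincar\'e functor $f$ we let $\K(f)$, $\LL(f)$ and $\Delta(f)$ be the fibers of the induced maps.

\begin{definition}
We let $F^m\LL(\C)$ be the fiber of $\LL(\C)\to(\tau_{<m}\K(\C))^t$, and $F^m\LL(f)$ the fiber of $\LL(f)\to(\tau_{<m}\K(f))^t$.
\end{definition}

In the relative case we truncate after taking the fiber. There is a natural map from $F^m\LL(f)$ to $F^m\LL$ of the source of $f$, and in both cases there is a fiber sequence
\begin{equation}\label{fibseq}
\Delta\longrightarrow F^m\LL\longrightarrow(\tau_{\geq m}\K)^t.
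\end{equation}

\begin{lemma}\label{square}
Let $R$ be $\Z[\pi]$ or $\OO[\pi]$, for any group $\pi$. Consider the maps $f\colon R\to R\otimes\Z_2$ and $f'\colon R[\half]\to R\otimes\Q_2$. Then $\Delta(f)\to\Delta(f')$ is an equivalence, and the fiber of $\K(f)\to\K(f')$ is $(-1)$-truncated. In particular $F^2\LL(f)\to F^2\LL(f')$ is an equivalence.
\end{lemma}

\begin{proof}
The map $f$ is flat and it is an isomorphism modulo every power of $2$. It therefore induces an equivalence on the Poincar\'e categories of perfect complexes which become acyclic after inverting $2$. The Verdier quotients by these subcategories are dense in the perfect complexes over $R[\half]$ and $R\otimes \Q_2$. The claims follow from i), ii) and \eqref{fibseq}.
\end{proof}

\subsection{Simple $L$-theory and the assembly map}

The functor which sends a space to the real $K$-theory of its fundamental groupoid with coefficients in $R$ has an assembly map $\KR(R)\wedge B\pi_+\to\KR(R[\pi])$, where $B\pi$ has the trivial involution (compare \cite[\S2]{DO}). We let $\Wh(\pi)$ be the cofiber of the underlying map $\K(\Z)\wedge B\pi_+\to\K(\Z[\pi])$. Its homotopy groups in degrees $0$ and $1$ are the reduced projective class group and the Whitehead group. The Rothenberg sequences identify simple $L$-theory as
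\[
\LL^s(\Z[\pi])=\fib\big(\LL(\Z[\pi])\longrightarrow(\tau_{<2}\Wh(\pi))^t\big),
\]
see \cite{WW}. In these terms a simple Poincar\'e complex is a Poincar\'e complex with a null-homotopy of its class in $(\tau_{<2}\Wh(\pi))^{h\Z/2}$. The map $\K(\Z[\pi])\to\Wh(\pi)$ induces a map $F^2\LL(\Z[\pi])\to\LL^s(\Z[\pi])$. The tautological null-homotopy of $\K(\Z)\wedge B\pi_+\to\Wh(\pi)$ lifts the projective assembly map to $\LL^s(\Z[\pi])$. This lift is natural, and it is the identity for a point. By the uniqueness of assembly maps \cite{WWa} it is the map $\A$ of the introduction.

\begin{lemma}\label{lift}
Let $T$ be an $m$-connective spectrum with a map to $\Sigma^\infty B\pi_+$, where $m\geq2$. The restricted assembly map $\LL(R)\wedge T\to\LL(R[\pi])$ has a canonical lift to $F^m\LL(R[\pi])$. For $R=\Z$, its composite with $F^m\LL(\Z[\pi])\to\LL^s(\Z[\pi])$ is the restriction of $\A$.
\end{lemma}

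\begin{proof}
The composite to $(\tau_{<m}\K(R[\pi]))^t$ factors through the Tate construction of the map
\[
\K(R)\wedge T\longrightarrow\tau_{<m}\K(R[\pi]).
\]
This map has an essentially unique null-homotopy because its source is $m$-connective, and this null-homotopy defines the lift. For the same reason the two resulting null-homotopies of $\K(\Z)\wedge T\to\tau_{<2}\Wh(\pi)$ agree.
\end{proof}

\section{The higher signatures}\label{secsign}

Let $M$ be a closed oriented smooth $n$-manifold with a map to $B\pi$. The chain complex $P$ of the associated covering is a simple symmetric Poincar\'e complex over $\Z[\pi]$. We denote by
\[
\sig(M)\in\LL_n(\Z[\half][\pi])
\]
the class of $P[\half]$ in projective $L$-theory. By Ranicki's product formula \cite{Ran80,Ran92}, the simple surgery obstruction of $M\times E_8$ is $P\otimes E_8$. It is the image of $[M]$ under
\[
\MSO\wedge B\pi_+\stackrel{E_8}{\longrightarrow}\LL(\Z)\wedge B\pi_+\stackrel{\A}{\longrightarrow}\LL^s(\Z[\pi]).
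\]

\subsection{The Milnor form has filtration two}

\begin{lemma}\label{liftE8}
There is a class $e\in\pi_0F^2\LL(\Z\to\Z_2)$ which maps to $E_8\in\LL_0(\Z)$.
\end{lemma}

\begin{proof}
The group $\LL_0(\Z_2)\cong\Z/2$ is detected by the Arf invariant modulo $2$, which is zero for $E_8$. Thus $E_8$ lifts to $\LL_0(\Z\to\Z_2)$. It remains to see that $\pi_0(\tau_{<2}X)^t=0$, where $X=\K(\Z\to\Z_2)$.

The spectrum $X$ is connective, and $\pi_0X=\Z_2^\times/\{\pm1\}\cong\Z_2$. The duality inverts units, so it acts on this group by $-1$, and $\hat{H}^0(\Z/2;\pi_0X)=0$. The group $\pi_1X$ is the cokernel of $\K_2(\Z)\to\K_2(\Z_2)$. We have $\K_2(\Z_2)=\K_2(\Q_2)$ by \cite{DS}. This group is the sum of a uniquely divisible group and of a group of order two generated by $\{-1,-1\}$, see \cite{Mer}. Hence $\pi_1X$ is uniquely divisible and its Tate cohomology vanishes.
\end{proof}

\begin{proposition}\label{product}
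Let $\pi$ be any group. If $\sig(M)=0$, then $P\otimes E_8=0$ in $\LL^s_n(\Z[\pi])$.
\end{proposition}

\begin{proof}
Tensoring with $P$ defines compatible Poincar\'e functors from $R$ to the $n$-fold shift of $R[\pi]$, for $R=\Z,\Z_2,\Z[\half]$ and $\Q_2$. We obtain a commutative diagram
\[
\begin{array}{ccccc}
\pi_0F^2\LL(\Z)&\longleftarrow&\pi_0F^2\LL(\Z\to\Z_2)&\stackrel{\cong}{\longrightarrow}&\pi_0F^2\LL(\Z[\half]\to\Q_2)\\
\downarrow&&\downarrow&&\downarrow\\
\pi_nF^2\LL(\Z[\pi])&\longleftarrow&\pi_nF^2\LL(\Z[\pi]\to\Z_2[\pi])&\stackrel{\cong}{\longrightarrow}&\pi_nF^2\LL(\Z[\half][\pi]\to\Q_2[\pi])
\end{array}
\]
where the isomorphisms are from Lemma \ref{square}. By assumption $P[\half]$ has a Lagrangian, which is a perfect complex over $\Z[\half][\pi]$. Tensoring with it factors the right vertical map through $F^2\LL$ of the base-change functor between the metabolic categories of $\Z[\half][\pi]$ and $\Q_2[\pi]$. This spectrum is trivial by iii). It follows that $P\otimes e'=0$ in $\pi_nF^2\LL(\Z[\pi])$, where $e'\in\pi_0F^2\LL(\Z)$ is the image of the class $e$ of Lemma \ref{liftE8}.

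We claim that $P\otimes e'$ maps to $P\otimes E_8$ in $\LL^s_n(\Z[\pi])$. The fiber of $\GW(\Z)\to(\tau_{<2}\K(\Z))^{h\Z/2}$ maps to $F^2\LL(\Z)$ with fiber $(\tau_{\geq2}\K(\Z))_{h\Z/2}$, and hence surjectively on $\pi_0$. Thus $e'$ is represented by a quadratic Poincar\'e complex $Q$, cobordant to $E_8$, with an equivariant null-homotopy of its class $[Q]$ in $\tau_{<2}\K(\Z)$. The class of $P\otimes Q$ in the $\K(\Z)$-module $\tau_{<2}\Wh(\pi)$ is the product $[P]\cdot[Q]$. It has two equivariant null-homotopies. The one which comes from $[Q]$ defines the image of $P\otimes e'$. The one which comes from the simple structure of $P$ defines Ranicki's product $P\otimes Q=P\otimes E_8$. They agree, since the product of the two null-homotopies is a homotopy between them.
\end{proof}

\subsection{The symmetric signature away from $2$}

\begin{lemma}\label{generators}
Let $S\subset\widetilde{\Omega}^{SO}_\ast(B\pi)$ be a set of bordism classes whose fundamental classes generate $\widetilde{H}_\ast(\pi;\Z)$. If $\sig$ vanishes on $S$, then it vanishes on every class in $\Omega^{SO}_\ast(B\pi)$ of signature zero.
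\end{lemma}

\begin{proof}
The map $\sig$ is obtained by assembly from the composite $\MSO\to\LL^{sym}(\Z)\to\LL(\Z[\half])$, where $\LL^{sym}$ is periodic symmetric $L$-theory \cite{Ran92}. Localization and d\'evissage \cite{Ran81} give a fiber sequence
\[
\LL^{sym}(\Z)\longrightarrow\LL(\Z[\half])\longrightarrow\LL^{sym}(\F_2).
\]
The homotopy of the middle term is $W(\Z[\half])\cong \Z\oplus\Z/2$ in degrees divisible by $4$, and it is zero otherwise. In these degrees the second map is the residue map onto $W(\F_2)=\Z/2$, whose kernel is $W(\Z)=\Z$. The last term is a wedge of Eilenberg--MacLane spectra \cite{TW}. We project it onto $\bigvee_i\Sigma^{4i}H\F_2$, and we let $E$ be the connective cover of the fiber of the resulting map out of $\LL(\Z[\half])$. Then $\MSO\to\LL(\Z[\half])$ factors through $E$. The homotopy of $E$ is $\Z$ in the degrees $4i\geq0$ and zero otherwise, and $\MSO\to E$ induces the signature.

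By the Atiyah--Hirzebruch spectral sequence, the images of the classes $s\times(\mathbb{CP}^2)^i$ with $s\in S$ generate $\widetilde{E}_\ast(B\pi)$. The map $\sig$ vanishes on them by multiplicativity. Finally, a class of signature zero maps into $\widetilde{E}_\ast(B\pi)$.
\end{proof}

\begin{proposition}\label{sigzero}
Let $\pi$ be a finite $2$-group. If $\sign(M)=0$, then $\sig(M)=0$.
\end{proposition}

\begin{proof}
We argue by induction on the order of $\pi$. Let us call a $2$-group basic if it is cyclic, generalized quaternion, or dihedral or semidihedral of order at least $16$.

Suppose that $\pi$ is not basic. The ring $\Z[\half][\pi]$ is a product of rings with involution $\Lambda_V$, indexed by the irreducible rational representations $V$ of $\pi$. By the theorem of Roquette (see \cite{HTW}) there is a basic subquotient $H/N$ of $\pi$, with a faithful irreducible representation $V_0$, such that $V=\operatorname{Ind}_H^\pi V_0$ and $\operatorname{End}_\pi V=\operatorname{End}_HV_0$. Let $\epsilon\in\Z[\half][H]$ be the central idempotent of $V_0$. It is fixed by the involution. By Frobenius reciprocity it acts on $V$ as the projection onto $V_0$, and as zero on the other irreducible representations of $\pi$. Hence $\sum_{g\in\pi/H}g\epsilon g^{-1}$ is the unit of $\Lambda_V$, and $\epsilon\Lambda_V\epsilon=\Lambda_{V_0}$. Multiplication by $\epsilon$ is therefore a Hermitian Morita equivalence. It sends the $V$-component of $\sig(M)$ to the $V_0$-component of $\sig(M_H\to B(H/N))$, where $M_H$ is the covering of $M$ associated to $H$. Since $M_H$ has signature zero and $H/N$ is smaller than $\pi$, this component vanishes.

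Suppose that $\pi$ is basic. We apply Lemma \ref{generators}. Every class in the reduced integral homology of a $2$-group is the fundamental class of a reduced bordism class, because $\MSO_{(2)}$ is a wedge of Eilenberg--MacLane spectra. By induction, $\sig$ vanishes on the reduced classes which come from proper subgroups.

If $\pi$ is cyclic or quaternion, $\widetilde{H}_\ast(\pi;\Z)$ is generated by such classes and by the linear space forms $S^{2k-1}/\pi$. The complex of a space form is acyclic over $\Lambda_V$ for every non-trivial $V$, and $\LL_{2k-1}(\Z[\half])=0$. Thus $\sig$ vanishes on its reduced bordism class.

If $\pi$ is dihedral or semidihedral, we claim that the proper subgroups generate $\widetilde{H}_\ast(\pi;\Z)$. Dually, let $y\in\widetilde{H}^i(\pi;\Z)$ restrict to zero on every proper subgroup. We recall the following from the calculations of \cite{Handel,EP}. The mod $2$ cohomology of $\pi$ is detected on proper subgroups. The group $\widetilde{H}^i(\pi;\Z)$ is elementary abelian unless $i=4k>0$, in which case it has in addition one cyclic summand of order $|\pi|/2$. Thus $y$ is divisible by $2$, and we may assume that $i=4k$. Let $C$ be the cyclic subgroup of index two. The second Chern class of a faithful two-dimensional complex representation of $\pi$ restricts to a generator of $H^4(C;\Z)$. Hence $2H^{4k}(\pi;\Z)\to2H^{4k}(C;\Z)$ is a surjection between groups of the same order, and $y=0$.
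\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsign}]
The formula for $M\times E_8$ holds when $M\to B\pi$ is constant. We therefore need to show that the obstruction vanishes on $\widetilde{\Omega}^{SO}_\ast(B\pi)$. This is a torsion group. Its odd part maps to zero because $\LL^s_\ast(\Z[\pi])$ has no odd torsion. Its $2$-primary part comes from a Sylow $2$-subgroup, and it maps to zero by Propositions \ref{product} and \ref{sigzero}.

By \cite{TW}, the obstruction of $M^j\times E_8$ is $\mathcal{I}_j$ of the fundamental class of $M$ plus terms in the images of the maps $\mathcal{I}_{j-4i}$ with $i>0$. The $\mathcal{I}_0$-term is $\sign(M)\cdot E_8$. The fundamental classes generate $H_j(\pi;\Z_{(2)})$, so by induction on $j$ the two statements of the theorem are equivalent.
\end{proof}

\section{The nilpotence theorem}\label{secnil}

The generator of $\OO$ satisfies $\rho+\bar\rho=1$ and $\rho\bar\rho=-1$. The prime $2$ is inert, so that $\OO_2:=\OO\otimes\Z_2$ is the ring of Witt vectors of $\F_4$, and its involution is the Frobenius. We will use these two properties away from $2$ and at $2$, respectively.

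\subsection{Nilpotence of the Euler class}

For a $\Z/2$-spectrum $X$ we let $h\colon X\to\Z/2_+\wedge X\to X$ be the composite of the transfer and the fold map. We denote by $L_{K(1)}$ the $K(1)$-localization at the prime $2$, and we set
\[
Q(X):=\fib\big(X/2\longrightarrow L_{K(1)}X/2\big).
\]
The functor $Q$ is exact and it commutes with sums.

\begin{definition}
A bounded below $\Z/2$-spectrum $X$ is admissible if $h$ is equivariantly homotopic to multiplication by $2$, and $Q(X)$ is $1$-truncated.
\end{definition}

\begin{lemma}\label{htwo}
Let $R$ be an $\OO$-algebra with an involution extending that of $\OO$. Then $\LL_\ast(R)$ is killed by $2$, and $h\simeq2$ on $\K(R)$, naturally in $R$.
\end{lemma}

\begin{proof}
In the Hermitian form $\langle1,1\rangle$ over $\OO$, the vectors $v=(1,\rho)$ and $(1,0)-\rho v$ are a hyperbolic basis. Tensoring with $\langle1,1\rangle$ induces multiplication by $2$. Tensoring with the hyperbolic plane factors through the hyperbolic category, and it induces $h$ on $\K(R)$ and zero on $\LL(R)$.
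\end{proof}

\begin{lemma}\label{eight}
Let $X$ be admissible and let $T$ be a $10$-connective $\Z/2$-spectrum. For every map $T\to X^\wedge$, the composite $S^{-8\sigma}\wedge T\to T\to X^\wedge$ is null.
\end{lemma}

\begin{proof}
We give $\KO$ the trivial action. The representation $4\sigma$ has a spin structure, and hence a Thom isomorphism $\KO\wedge S^{4\sigma}\simeq\KO\wedge S^4$ \cite{Atiyah}. Under this isomorphism $a^4$ is multiplication by the Euler class in
\[
\KO^4_{\Z/2}(\ast)=\KO^4(\ast)\otimes RO(\Z/2).
\]
The Euler class is non-equivariantly trivial, and it is therefore a multiple of $1-\sigma$. Multiplication by $1-\sigma$ is the map $2-h$, which is null on $\KO\wedge X$ because it is null on $X$. Thus $a^4$ is null on $\KO\wedge X$. Since $L_{K(1)}X$ is the fiber of the self-map $\psi^3-1$ of $L_{K(1)}(\KO\wedge X)$, the map $a^8$ is null on $L_{K(1)}X$.

Our composite therefore lifts to the fiber of $X^\wedge\to L_{K(1)}X$. This fiber is $2$-complete and its reduction modulo $2$ is $Q(X)$, so it is $1$-truncated. The lift is null because $S^{-8\sigma}\wedge T$ is $2$-connective.
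\end{proof}

\begin{lemma}\label{tatenull}
Let $X$ be a bounded below $\Z/2$-spectrum. If the map $S^{-n\sigma}\wedge\tau_{\geq m+n}X\to X^\wedge$ is null, then so is $(\tau_{\geq m+n}X)^t\to(\tau_{\geq m}X)^t$.
\end{lemma}

\begin{proof}
By assumption the map $S^{-n\sigma}\wedge\tau_{\geq m+n}X\to(\tau_{\geq m}X)^\wedge$ lifts to $\Sigma^{-1}(\tau_{<m}X)^\wedge$, which is $(m-1)$-truncated. It is null because its source is $m$-connective. Its Tate construction is the map in question.
\end{proof}

\begin{lemma}\label{sums}
Let $X$ be a sum of connective admissible $\Z/2$-spectra $X_i$. Then $\bigvee_iX_i^t\to X^t$ is an equivalence.
\end{lemma}

\begin{proof}
Let $C_m$ be the cofiber of $\bigvee_i(\tau_{\geq m}X_i)^t\to(\tau_{\geq m}X)^t$. Tate cohomology commutes with sums of modules, so that $C_{m+1}\to C_m$ is an equivalence for all $m$. The spectrum $X$ is admissible as well. By Lemmas \ref{eight} and \ref{tatenull}, in both towers the map from stage $m+8$ to stage $m$ is null when $m\geq2$. Hence the equivalence $C_{18}\to C_2$ is zero on homotopy groups, and $C_0$ is trivial.
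\end{proof}

\subsection{Group-rings away from $2$}

We will use two theorems about a smooth projective variety $Y$ over a field of characteristic different from $2$. We assume that the virtual mod $2$ cohomological dimensions of the residue fields of $Y$ are bounded by an integer $d$. The homotopy limit theorem of \cite{BKSO} states that $\Delta/2$ vanishes on the perfect complexes over $Y$, with the duality defined by any shift of a line bundle. The Quillen--Lichtenbaum theorem, in the form of \cite{RO}, states that $\K(Y)/2\to L_{K(1)}\K(Y)/2$ is an isomorphism in positive degrees $\geq d-1$.

\begin{lemma}\label{semisimple}
Let $A$ be a finite dimensional semisimple algebra with involution over $\Q$, over $\Q_2$ or over a finite field of odd order. Suppose that its simple factors have index at most $2$, and that those on which the involution is of the first kind are split. Then $Q(\K(A))$ is $1$-truncated and $\Delta(A)/2=0$.
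\end{lemma}

\begin{proof}
Every simple factor is Morita equivalent to a possibly split quaternion algebra $D$ over its center $k$. By \cite{Quillen}, $\K(D)$ is a summand of the $K$-theory of the associated conic. For this conic we can take $d=3$, which proves the first claim.

For the second claim, the factors which are swapped by the involution form a hyperbolic category, on which $\Delta$ vanishes. A factor of the first kind is Morita equivalent to its center, up to a shift of the duality, and the homotopy limit theorem applies to it.

Let us consider a factor of the second kind, with fixed field $k_0\subset k$. The corestriction of $D$ to $k_0$ is then trivial. Therefore the Weil restriction of the conic is a smooth quadric surface $Y\subset\mathbb{P}^3_{k_0}$, with even Clifford algebra $D$ \cite[\S\S3,15]{KMRT}. By \cite{Swan} the perfect complexes over $Y$ have a semi-orthogonal decomposition
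\[
\langle \mathcal{O}_Y(-1),\ \mathcal{S},\ \mathcal{O}_Y\rangle.
\]
Here $\mathcal{S}$ is generated by the vector bundles which are geometrically sums of the line bundles of bidegrees $(-1,0)$ and $(0,-1)$, and these bundles form a category equivalent to that of finitely generated $D$-modules. The duality with values in $\mathcal{O}_Y(-1)$ swaps the two outer terms. It also swaps the two bidegrees, so it preserves the category of $D$-modules and it induces the non-trivial automorphism of $k/k_0$ on its center. By the Skolem--Noether theorem and Hilbert's Theorem 90 all such dualities are equivalent. Thus $\mathcal{S}$ is the Poincar\'e category of our factor. By the isotropic decomposition theorem of \cite{C2}, $\KR(Y,\mathcal{O}_Y(-1))$ is the sum of $\KR(\mathcal{S})$ and of the real $K$-theory of a hyperbolic category. The homotopy limit theorem for $Y$ now gives $\Delta(\mathcal{S})/2=0$.
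\end{proof}

\begin{proposition}\label{away}
Let $\pi$ be a finite $2$-group, and let $R$ be $\OO[\half][\pi]$ or $\OO_2[\half][\pi]$. Then $Q(\K(R))$ is $1$-truncated and $\Delta(R)/2=0$.
\end{proposition}

\begin{proof}
The simple factors of $\Q[\pi]$ have index at most $2$, by Roquette's theorem. Thus Lemma \ref{semisimple} applies to $\Q(\sqrt5)[\pi]$ and to $\OO_2[\half][\pi]=\Q_2(\sqrt5)[\pi]$, which have no factors of the first kind.

Let $R=\OO[\half][\pi]$, which is a maximal order. We set $\varpi_5=\sqrt5$, and $\varpi_p=p$ for the other odd primes $p$. Then $\bar\varpi_p=\pm\varpi_p$, and $R/\varpi_p$ is a finite semisimple ring to which Lemma \ref{semisimple} applies. The push-forward from $R/\varpi_p$ to the torsion complexes over $R$ preserves the duality up to a shift and a sign. Localization and d\'evissage, see \cite{Quillen} for $\K$ and \cite{QSS,BW} for $\LL$, give a fiber sequence
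\[
\bigvee_p\K(R/\varpi_p)\longrightarrow\K(R)\longrightarrow\K(\Q(\sqrt5)[\pi])
\]
and a compatible one in $L$-theory, where the left-hand terms carry the shifted dualities. The first claim follows. The spectra $\K(R/\varpi_p)$ are admissible by Lemmas \ref{htwo} and \ref{semisimple}. By Lemma \ref{sums} we therefore obtain the same fiber sequence for $\Delta$, and this proves the second claim.
\end{proof}

\subsection{The $2$-adic group-ring and the cyclotomic trace}

For a finite $2$-group $\pi$ the ring $\OO_2[\pi]$ is complete and local, with residue field $\F_4$.

\begin{proposition}\label{twoadic}
The map $a^2$ is null on $\K(\OO_2[\pi]\to\F_4)^\wedge$, and $\Delta(\OO_2[\pi])=0$.
\end{proposition}

\begin{proof}
Let $W$ be the ring of Witt vectors of $\overline{\F}_2$ and $\varphi$ its Frobenius. We set
\[
X=\K(\OO_2[\pi]\to\F_4)^\wedge\qquad\mbox{and}\qquad Y=\K(W[\pi]\to\overline{\F}_2)^\wedge.
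\]
The group $\Z\times\Z/2$ acts on $Y$, through $\varphi$ and through the duality of the $W$-linear involution of $W[\pi]$. It acts compatibly on $X$ through $\Z/2\times\Z/2$, and the duality action of the ring with involution $\OO_2[\pi]$ is that of the diagonal. By restricting along the diagonal $\Z\to\Z\times\Z/2$ we obtain a map of $\Z/2$-spectra
\[
X\longrightarrow Y^{h2\Z}.
\]

We claim that it is an equivalence. This can be checked non-equivariantly, where the target is the fiber of $1-\varphi^2$. For these group-rings $2$-adic $K$-theory and topological cyclic homology are continuous with respect to the powers of the radical, by Hesselholt and Madsen \cite{HM}. Together with McCarthy's theorem \cite{McC} for nilpotent ideals, this shows that the cyclotomic trace identifies $X$ and $Y$ with the corresponding relative $\TC$ spectra. Since $\TC$ is an exact functor of cyclotomic spectra, it is sufficient to show that
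\[
\THH(\OO_2\otimes B)\longrightarrow\THH(W\otimes B)\xrightarrow{1-\varphi^2}\THH(W\otimes B)
\]
is a fiber sequence after $2$-completion, for $B=\Z[\pi]$ and $B=\F_2$. By \'etale base change \cite{GH}, this is the completed tensor product of $\THH(B)$ with the exact sequence $0\to\OO_2\to W\xrightarrow{1-\varphi^2}W\to0$. This proves the claim.

The $\Z/2$-spectrum $Y^{h2\Z}=F(\Z/2_+,Y)^{h\Z}$ is the fiber of a self-map of an induced spectrum. Hence $a^2$ is null on $X$, and $X^t=0$. On the other hand $\LL(\OO_2[\pi])\to\LL(\F_4)$ is an equivalence, by Wall's reduction theorem for the quadratic $L$-groups of complete rings \cite{WallIII}. Thus $\Delta(\OO_2[\pi])\simeq\Delta(\F_4)$. The $L$-groups of $\F_4$ with the Galois involution are zero in odd degrees, and in even degrees they are $\Z/2$, detected by the rank. Since $\K(\F_4)^\wedge=H\Z_2$, the map $\Xi$ is the rank modulo $2$, and it is an equivalence.
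\end{proof}

\begin{proof}[Proof of Theorem \ref{thmnil}]
Let $R=\OO[\pi]$. By Lemma \ref{square} and Propositions \ref{away} and \ref{twoadic} we have $\Delta(R)/2=0$. Both $\LL(R)$ and $\K(R)^t$ are $2$-complete, the first one by Lemma \ref{htwo}. Hence $\Delta(R)=0$. This is the first claim, and by \eqref{fibseq} it identifies $F^m\LL(R)$ with $(\tau_{\geq m}\K(R))^t$.

Let us consider the fiber sequence
\[
X\longrightarrow\K(R)\longrightarrow\K(\OO_2[\pi]).
\]
By Lemma \ref{square}, $X$ differs from $\K(\OO[\half][\pi]\to\OO_2[\half][\pi])$ by a $(-1)$-truncated spectrum, which is $K(1)$-acyclic. Therefore $X$ is admissible, by Lemma \ref{htwo} and Proposition \ref{away}.

Let $m\geq2$ and $T=\tau_{\geq m+10}\K(R)$. The map $T\to\K(\F_4)^\wedge=H\Z_2$ is null, so that $T\to\K(\OO_2[\pi])^\wedge$ lifts to the relative term of Proposition \ref{twoadic}. It therefore becomes null on $S^{-2\sigma}\wedge T$, and the map $S^{-2\sigma}\wedge T\to\K(R)^\wedge$ lifts to $X^\wedge$. The source of this lift is $10$-connective. By Lemma \ref{eight} the map
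\[
S^{-10\sigma}\wedge T\longrightarrow\K(R)^\wedge
\]
is null, and the second claim follows from Lemma \ref{tatenull}.
\end{proof}

\section{Application to closed manifolds}\label{secapp}

Let $\lambda\colon\OO\to\Z$ be the linear map with $\lambda(1)=0$ and $\lambda(\rho)=1$. It satisfies $\lambda(\bar x)=-\lambda(x)$, and the pairing $\lambda(xy)$ is perfect. Restricting scalars and applying $\lambda$ to the coefficients defines a Poincar\'e functor from quadratic complexes over $\OO[\pi]$ to skew-quadratic complexes over $\Z[\pi]$. It induces transfer maps
\[
\lambda_\ast\colon\Sigma^2F^m\LL(\OO[\pi])\longrightarrow F^m\LL(\Z[\pi]),
\]
which commute with the assembly maps and with their canonical lifts from Lemma \ref{lift}. The following observation is used in the same way in \cite{HMTW}.

\begin{lemma}\label{kervaire}
The map $\lambda_\ast\colon\LL_0(\OO)\to\LL_2(\Z)\cong\Z/2$ is surjective.
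\end{lemma}

\begin{proof}
The Hermitian form $\langle1\rangle$ has the quadratic refinement $\rho\bar xy$. The quadratic function of its transfer sends $x$ to $\lambda(\rho\bar xx)=\bar xx$ modulo $2$. This is $1$ on the three non-zero elements of $\OO/2=\F_4$, so its Arf invariant is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmarf}]
The reduced $\LL(\Z)$-homology of $B\pi$ is torsion and $\LL^s_\ast(\Z[\pi])$ has no odd torsion, so we may localize at $2$. By the transfer, the map $T\to\Sigma^\infty B\pi$ then factors through a Sylow $2$-subgroup. We may thus assume that $\pi$ is a $2$-group.

The spectra $\MSO_{(2)}$ and $\LL(\OO)$ are wedges of Eilenberg--MacLane spectra \cite{TW}, and $\LL_\ast(\OO)$ is killed by $2$. We can therefore choose maps $H\Z_{(2)}\to\MSO_{(2)}$ and $H\F_2\to\LL(\OO)$ which send $1$ to the unit and to $\langle1\rangle$, respectively. By Lemma \ref{kervaire} the composites
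\[
H\Z_{(2)}\longrightarrow\MSO_{(2)}\stackrel{E_8}{\longrightarrow}\LL(\Z)_{(2)}
\qquad\mbox{and}\qquad
\Sigma^2H\F_2\longrightarrow\Sigma^2\LL(\OO)\stackrel{\lambda_\ast}{\longrightarrow}\LL(\Z)_{(2)},
\]
together with their $4$-periodic translates, define an equivalence from the wedge of their sources to $\LL(\Z)_{(2)}$. It is then sufficient to show that $\A$ vanishes on the images of $\pi_\ast(\MSO\wedge T)$ and of $\pi_\ast(\Sigma^2\LL(\OO)\wedge T)$.

The first group maps through $\widetilde{\Omega}^{SO}_\ast(B\pi)$, so this case follows from Theorem \ref{thmsign}. On the second group Lemma \ref{lift} factors $\A$ as
\[
\Sigma^2\LL(\OO)\wedge T\to\Sigma^2F^{12}\LL(\OO[\pi])\to\Sigma^2F^2\LL(\OO[\pi])\stackrel{\lambda_\ast}{\longrightarrow}F^2\LL(\Z[\pi])\to\LL^s(\Z[\pi]),
\]
and the second map is null by Theorem \ref{thmnil}. This proves the first statement. The second one is the case $T=\tau_{\geq12}\Sigma^\infty B\pi$.

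Finally, suppose that $\alpha(j)\geq12$, let $x\in H_j(\pi;\F_2)$, and set $k=\lfloor j/2\rfloor$. The Brown--Gitler spectrum $B(k)$ is a finite $2$-local spectrum with cells in dimensions between $0$ and $2k-\alpha(k)$. It has a map to $H\F_2$ such that $B(k)_j(Y)\to H_j(Y;\F_2)$ is surjective for every space $Y$ \cite{BG}. A lift of $x$ is dual to a map
\[
T:=\Sigma^jDB(k)\longrightarrow\Sigma^\infty B\pi_{(2)}
\]
which has $x$ in its image on mod $2$ homology. The bottom cell of $T$ has dimension $j-2k+\alpha(k)=\alpha(j)$. Thus $T$ is $12$-connective, and $\kappa_j(x)=0$ by the first statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cormain}]
The group $\LL^s_n(\Z[\pi_1M])$ injects into its localization at $2$. There, the formula of \cite{TW} expresses the obstruction of $f$ as the sum of the terms $\kappa_j(\Arf_j(f))$ with $j\equiv n-2$ modulo $4$, and of terms in the images of the maps $\mathcal{I}_j$ with $j\equiv n$ modulo $4$. The $\mathcal{I}_0$-term is $\frac18(\sign N-\sign M)\cdot E_8$. The other $\mathcal{I}_j$-terms vanish by Theorem \ref{thmsign}, and the $\kappa_j$-terms with $\alpha(j)\geq12$ vanish by Theorem \ref{thmarf}. The last statement follows from the fundamental theorem of surgery.
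\end{proof}

\end{document}
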